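\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem*{thm*}{\sc Theorem}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{defn}[thm]{\sc Definition}
\newtheorem{rem}[thm]{\sc Remark}

\title{Sharp systolic inequalities\\ for quarter-pinched two-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $g$ be a Riemannian metric on the two-sphere whose curvature satisfies $\min K\geq \frac14\max K>0$. We prove that the length $\ell_{\min}$ of its shortest closed geodesic and the length $\ell_{\max}$ of its longest simple closed geodesic satisfy
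\[
\ell_{\min}^2\leq \pi\Area(S^2,g)\leq \ell_{\max}^2-(\ell_{\max}-\ell_{\min})^2,
\]
with equality on either side exactly for Zoll metrics. This lowers the pinching constant in a theorem of Abbondandolo, Bramham, Hryniewicz and Salom\~ao from $0.8307\dots$ to $1/4$, and sharpens their upper bound. The proof encodes the geodesic flow by convex bodies in a singular three-sphere and compares their volumes by integral geometry.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

By a theorem of Croke \cite{cro88}, the {\em systolic ratio}
\[
\rho_{\rm sys}(g):=\frac{\ell_{\min}(g)^2}{\Area(S^2,g)}
\]
is bounded on the set of Riemannian metrics on $S^2$. Here $\ell_{\min}(g)$ is the least length of a non-constant closed geodesic. The ratio equals $\pi$ for the round metric, and more generally for every {\em Zoll} metric, that is, a metric whose geodesics are all closed and of equal length. Metrics approximating the double of a flat equilateral triangle have ratio close to $2\sqrt3$, so the bound $\rho_{\rm sys}\leq\pi$ requires some hypothesis.

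Babenko and Balacheff conjectured that this bound holds near the round metric, see \cite{bal06}. Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{abhs17} proved the conjecture in a quantitative form. Call $g$ {\em $\delta$-pinched} if its Gaussian curvature satisfies $\min K\geq\delta\max K>0$, and denote by $\ell_{\max}(g)$ the greatest length of a simple closed geodesic. They showed that
\begin{equation}\label{old}
\ell_{\min}(g)^2\leq\pi\Area(S^2,g)\leq\ell_{\max}(g)^2
\end{equation}
when $\delta>(4+\sqrt7)/8=0.8307\dots$, with equality only for Zoll metrics.

The first inequality has since been established near every Zoll metric, as a case of results on Reeb flows \cite{abhs18,bk21,ab23,abe25}, and for spheres of revolution \cite{abhs21}. For antipodally symmetric metrics it follows from Pu's inequality; see \cite{ct26} for recent symplectic developments in that direction. These results require a symmetry, or closeness to a Zoll metric. As far as we know, the pinching constant of \cite{abhs17} has not been lowered.

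The proof in \cite{abhs17} rests on a fixed point theorem for {\em monotone} area-preserving maps of the annulus. Its authors remark that (\ref{old}) would follow for all $\delta>1/4$ if monotonicity could be dropped. However, fixed point theorems of this kind fail for general area-preserving maps \cite{hut16,abhs18}. We reach the whole of this range, together with its endpoint, by a different method.

\begin{thm*}
Let $g$ be a smooth $\frac14$-pinched Riemannian metric on $S^2$. Then
\[
\ell_{\min}(g)^2\ \leq\ \pi\Area(S^2,g)\ \leq\ \ell_{\max}(g)^2-\bigl(\ell_{\max}(g)-\ell_{\min}(g)\bigr)^2 .
\]
If $g$ is Zoll, both inequalities are equalities. Otherwise both are strict.
\end{thm*}

In particular, (\ref{old}) holds for every $\delta\geq1/4$, and the Zoll metrics are the only maximisers of $\rho_{\rm sys}$ among quarter-pinched metrics. The upper bound is stronger than the one in (\ref{old}) for every such metric which is not Zoll. We do not claim that $1/4$ is the optimal constant, see Remark \ref{final}.

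\medskip

Here is an outline of the proof. As in \cite{abhs17}, we cut the sphere along a shortest closed geodesic, of length $L$, and study the geodesic chords of the two resulting disks $D_+$ and $D_-$. Rather than composing the two transition maps, we treat the disks separately. We scale $g$ so that $K>1$ and $\pi<L<2\pi$, and let $X$ be the unit three-sphere with cone angle $L$ along a great circle.

The endpoints and the two angles of a chord determine a geodesic of $X$, and the length of the chord determines a point on this geodesic. As the chord of $D_\pm$ varies, the point sweeps out a surface. Quarter-pinching implies that this surface bounds a convex body $B_\pm$. Denote its polar body by $P_\pm$. The area of the sphere is recovered from the identity
\[
V:=\vol P_++\vol P_--\vol B_+-\vol B_-=\tfrac12\bigl(\pi\Area(S^2,g)+L^2\bigr)-\pi L .
\]
Shortest segments between the bodies correspond to pairs of chords which close up. Therefore
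\[
d(B_+,B_-)=\tfrac12 L,\qquad d(P_+,P_-)=\pi-\tfrac12T,
\]
where $T$ is the length of some simple closed geodesic. The theorem then reduces to
\[
2L\Bigl(d(B_+,B_-)-\frac\pi2\Bigr)\leq V\leq 2L\Bigl(\frac\pi2-d(P_+,P_-)\Bigr).
\]
These inequalities are spherical relatives of the fact that the mean width of a convex body lies between its minimal width and its diameter, with Zoll metrics in the role of bodies of constant width. We prove them in Section \ref{sec1}. The bodies are constructed in Section \ref{sec2}, and the appendix contains the comparison estimates.

Some of the ideas used here are classical. The oriented great circles of $S^3$ form the space $S^2\times S^2$, and the graphs of area-preserving maps are locally the normal congruences of surfaces. Formula (\ref{Gamma}) below is an equivariant form of this correspondence, whose Lorentzian analogue is familiar from anti-de Sitter geometry, starting with \cite{mes07}. For Crofton's formula and for polarity in spherical integral geometry we refer to \cite{san76}.

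\section{Convex bodies in a three-sphere with a conical singularity}\label{sec1}

Fix $L\in(\pi,2\pi)$. Let $C_L$ be the flat cone of angle $L$. A point $w\in C_L$ has a modulus $|w|$ and an angle $\theta\in\R/L\Z$. We set
\[
\langle w,w'\rangle:=|w||w'|\cos|\theta-\theta'|_L ,
\]
where $|\cdot|_L\in[0,L/2]$ is the distance to $0$ in $\R/L\Z$. Let
\[
X:=\{(z,w)\in\C\times C_L\mid |z|^2+|w|^2=1\}.
\]
Writing $z=e^{i\xi}\cos r$ and $|w|=\sin r$, we give $X$ the metric $dr^2+\cos^2r\,d\xi^2+\sin^2r\,d\theta^2$. Thus $X$ is the spherical join of two circles \cite[I.5]{bh99}, and its distance is given by
\begin{equation}\label{dist}
\cos d\bigl((z,w),(z',w')\bigr)=\re(z\bar z')+\langle w,w'\rangle .
\end{equation}
The circle $\{w=0\}$ is the {\em axis}. Lifting $\theta$ to $\R$ and replacing $w$ by $|w|e^{i\theta}$ gives, away from the axis, a local isometry to $S^3\subset\C^2$, which we call a {\em development}. Since $L/2<\pi$, a shortest path between two points off the axis does not meet the axis.

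We identify each hemisphere $H_\pm:=\{\pm\re z>0\}$ with $M:=\R\times C_L$ by the chart
\[
v=(\zeta,w)\mapsto \frac{(\pm1+i\zeta,w)}{\sqrt{1+|v|^2}} .
\]
In a development this is the central projection, so geodesics become straight lines. Set $v\cdot v':=\zeta\zeta'+\langle w,w'\rangle$. Points $v\in H_+$ and $v'\in H_-$ are at distance greater than, equal to, or less than $\pi/2$ according as $v\cdot v'$ is less than, equal to, or greater than $1$.

\subsection{Axial bodies and their polars}

A {\em wedge} is a set $\{\theta_1\leq\theta\leq\theta_2\}\subset M$ with $\theta_2-\theta_1<\pi$, the axis included. It develops onto a convex subset of $\R^3$. A continuous function on $M$ is called {\em convex} if it is convex on every wedge. By continuity, it is enough that it be locally convex off the axis.

The function $v\mapsto v\cdot v'$ is convex for each $v'$. Indeed, it is locally linear where $|\theta-\theta'|_L<L/2$, and near the other points off the axis it is the maximum of two linear functions.

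\begin{defn}
An axial body in $H_\pm$ is a set $C=\{N\leq1\}$, where $N:M\to\R$ is convex, positively homogeneous of degree one, positive away from the origin, and satisfies
\begin{equation}\label{axial}
N(\zeta,0)\leq N(\zeta,w)\qquad\forall(\zeta,w)\in M.
\end{equation}
The poles of $C$ are the two points of $\partial C$ on the axis. The polar of $C$ is the set $C^*:=\{q\in X\mid d(q,C)\geq\pi/2\}$.
\end{defn}

Condition (\ref{axial}) says that $C$ contains $(\zeta,0)$ whenever it contains $(\zeta,w)$. Since $C$ contains a neighbourhood of the centre of $H_\pm$, its polar lies in $H_\mp$. There it is the set of those $\nu\in M$ for which $\nu\cdot v\leq N(v)$ for all $v$.

\begin{lem}\label{support}
Let $C=\{N\leq1\}$ be an axial body and $v$ a point off the axis. Let $\nu\in\R\times\C$ be a subgradient of $N$ at $v$ in a development. Then the angle of $\nu$ can be chosen within $\pi/2$ of the angle of $v$, and with this choice $\nu$ defines a point of $C^*$.
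\end{lem}

\begin{proof}
We compute in the development. By homogeneity and convexity, $\nu\cdot v=N(v)$, and $\nu\cdot v'\leq N(v')$ whenever $v'$ is on the axis or its angle differs from that of $v$ by less than $\pi$. Writing $v=(\zeta,w)$, we get $\nu\cdot(\zeta,0)\leq N(\zeta,0)\leq\nu\cdot v$. So the second components of $\nu$ and $v$ have non-negative inner product, which is the first claim.

Given $v'=(\zeta',w')\in M$, lift its angle to within $L/2$ of the angle of $\nu$. The product $\nu\cdot v'$ in $M$ then agrees with the developed one. If the two angles differ by less than $\pi/2$, then $\nu\cdot v'\leq N(v')$ by the above. Otherwise they differ by a number in $[\pi/2,\pi)$, and $\nu\cdot v'\leq\nu\cdot(\zeta',0)\leq N(\zeta',0)\leq N(v')$.
\end{proof}

\begin{lem}\label{graph}
Let $\xi_0\in\{0,\pi\}$ and $0<b<\pi/2$. Let $R:(\xi_0-b,\xi_0+b)\times\R/L\Z\to(0,\pi/2)$ be smooth and tend uniformly to zero at both ends. Assume that the surface $\{r=R(\xi,\theta)\}$ has positive principal curvatures as the boundary of $\{r\leq R(\xi,\theta)\}$. Then the closure of the latter set is an axial body.
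\end{lem}

\begin{proof}
In the chart the set has the form $\{|w|\leq\tilde R(\zeta,\theta)\}$. Central projection preserves local convexity, so $\tilde R$ is concave in $\zeta$. Hence $\tilde R-\zeta\,\partial_\zeta\tilde R\geq\tilde R(0,\theta)>0$. Every ray from the origin therefore meets the boundary once, and transversally unless it lies in the axis. So the gauge function $N$ is continuous, and off the axis it is smooth with non-negative Hessian. Condition (\ref{axial}) is clear.
\end{proof}

\subsection{Polar lines and Crofton's formula}

Let $\LL_\pm$ be the set of lines in $H_\pm$ which have a development of the form
\[
\Lambda=\bigl\{\bigl(a+bs,\ e^{i\theta_0}(c+is)\bigr)\mid s\in\R\bigr\},\qquad a\in\R,\quad b\neq0,\quad c>0 .
\]
Along $\Lambda$ the angle ranges over $(\theta_0-\pi/2,\theta_0+\pi/2)$, and we call $\theta_0$ the {\em middle angle}. Almost every tangent vector of $H_\pm$ is tangent to such a line. The developed points $\nu$ with $\nu\cdot v=1$ for all $v\in\Lambda$ form the line
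\[
\Bigl\{\Bigl(s,\ e^{i\theta_0}\Bigl(\frac{1-as}{c}-ibs\Bigr)\Bigr)\Bigm| s\in\R\Bigr\},
\]
which is of the same type. We define the {\em polar line} $\Lambda^\perp\in\LL_\mp$ by giving the angle $\theta_0$ to the point $s=0$. Equivalently, we require the middle angles of $\Lambda$ and $\Lambda^\perp$ to differ by less than $\pi/2$. This condition is symmetric, so $\Lambda^{\perp\perp}=\Lambda$.

Developments identify $\LL_\pm$ locally with the Grassmannian of two-planes in $\R^4$, and the transition maps are induced by rotations. So $\LL_\pm$ inherits the rotation invariant measure $\mu$. Passing to the polar line corresponds to taking the orthogonal complement, and hence preserves $\mu$.

Up to a constant factor, the Liouville measure on the unit tangent bundle is the product of $\mu$ and arc length. Integrating $|df|$ over this bundle, we see that $\mu$ can be normalised so that
\begin{equation}\label{crofton}
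\int_{H_\pm}|\nabla f|\,d\!\vol=\frac12\int_{\LL_\pm}{\rm Var}(f|_\Lambda)\,d\mu(\Lambda)
\end{equation}
for every compactly supported Lipschitz function $f$, where ${\rm Var}$ is the total variation. By letting $f$ approximate the characteristic function of the ball of radius $R$ about the centre of $H_\pm$, we find that the lines meeting this ball have measure $2L\sin^2R$. Therefore
\begin{equation}\label{mass}
\mu(\LL_\pm)=2L .
\end{equation}

\begin{lem}\label{lines}
Let $\Lambda\in\LL_+$.
\begin{enumerate}[(i)]
\item If $p\in\Lambda$ and $q\in\Lambda^\perp$, then $d(p,q)\leq\pi/2$.
\item If $\Lambda$ misses an axial body $C\subset H_+$, then $\Lambda^\perp$ meets $C^*$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The lifted angles of $p$ and $q$ differ by some $\Delta\in[0,3\pi/2)$, and the developed product of $p$ and $q$ is $1$. So it is enough to check that $\cos|\Delta|_L\geq\cos\Delta$. This is clear if $\Delta\leq\pi$. If $\Delta>\pi$, the bounds $\pi<L<2\pi$ give $|\Delta|_L\leq|\Delta-L|\leq2\pi-\Delta<\pi$, and the claim follows.

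(ii) The gauge $N$ of $C$ attains its minimum $\lambda>1$ on $\Lambda$ at some point $v$. It has a subgradient $\nu$ at $v$ which is orthogonal to the direction of $\Lambda$. As $\nu\cdot v=\lambda$, the point $\nu/\lambda$ lies on the developed polar line. The angle it receives from Lemma \ref{support} and the angle it has on $\Lambda^\perp$ both differ from $\theta_0$ by less than $\pi$. Being congruent modulo $2\pi$, they coincide. Thus $\nu/\lambda\in\Lambda^\perp\cap C^*$.
\end{proof}

\subsection{Volumes and distances}

The following theorem is the goal of this section.

\begin{thm}\label{convex}
Let $B_\pm\subset H_\pm$ and $P_\pm\subset H_\mp$ be axial bodies with $B_\pm^*=P_\pm$ and $P_\pm^*=B_\pm$. Set
\[
V:=\vol P_++\vol P_--\vol B_+-\vol B_- ,
\]
and let $t>0$.
\begin{enumerate}[(i)]
\item Assume that $d(B_+,B_-)=\pi/2+t$, and that both arcs of the axis between $B_+$ and $B_-$ have this length. Then $V\geq2Lt$.
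\item Assume that $d(P_+,P_-)=\pi/2-t$. Then $V\leq2Lt$.
\end{enumerate}
In either case, equality implies that $d(p,B_-)=d(B_+,B_-)$ for every $p\in\partial B_+$.
\end{thm}

\begin{proof}
In both cases $t<\pi/2$. For $s\in[0,t]$ set
\[
P_\pm^s:=\{d(\cdot,B_\pm)\geq\pi/2+s\}\subset P_\pm,\qquad \rho_\pm:=\max\{d(\cdot,B_\pm)-\pi/2,\,0\}.
\]
By (\ref{dist}), in the chart $P^s_\pm$ is the set where the convex function
\begin{equation}\label{Fs}
v\mapsto\max_{q\in B_\pm}\frac{v\cdot q-1}{\sqrt{1+|q|^2}}+\sin s\,\sqrt{1+|v|^2}
\end{equation}
is non-positive. So $P_\pm^s$ meets each line in an interval. It follows that the total variation of $f_\pm:=\min\{\rho_\pm,t\}$ along a line $\Lambda$ is twice its maximum on $\Lambda$. Denote this maximum by $h_\pm(\Lambda)$. Almost everywhere, $|\nabla f_\pm|$ is the characteristic function of $P_\pm\setminus P_\pm^t$. Hence (\ref{crofton}) gives
\begin{equation}\label{key}
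\vol P_++\vol P_--\vol P_+^t-\vol P_-^t=\int_{\LL_+}\bigl(h_-(\Lambda)+h_+(\Lambda^\perp)\bigr)\,d\mu(\Lambda).
\end{equation}

(i) The set $P_-^s$ contains the closed $(t-s)$-neighbourhood of $B_+$. We claim that it is an axial body. It is compact, and the function (\ref{Fs}) which defines it is negative at the origin, an interior point of $B_+$. So its gauge is continuous and convex. To check (\ref{axial}), let $(z,w)\in P_-^s$. By (\ref{dist}), the point $(z/|z|,0)$ also has distance at least $\pi/2+s$ from both poles of $B_-$. By the assumption on the two arcs, it lies within $t-s$ of $B_+$, and hence in $P_-^s$. This proves the claim.

Suppose that $h_-(\Lambda)<s\leq t$. Then $\Lambda$ misses $P_-^s$, so by Lemma \ref{lines} (ii) some $q\in\Lambda^\perp$ has distance at least $\pi/2$ from $P_-^s$. Consequently $d(q,B_+)\geq\pi/2+t-s$, and $h_+(\Lambda^\perp)\geq t-s$. Letting $s$ decrease to $h_-(\Lambda)$, we obtain
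\[
h_-(\Lambda)+h_+(\Lambda^\perp)\geq t ,
\]
which is also true when $h_-(\Lambda)=t$. Since $B_\pm\subset P_\mp^t$, formulas (\ref{key}) and (\ref{mass}) give $V\geq2Lt$.

(ii) A shortest path from $p\in P_-$ to $q\in P_+$ meets $\partial P_-$ and then $\partial P_+$. The function $\rho_\pm$ is $1$-Lipschitz and vanishes on $\partial P_\pm$. Thus
\begin{equation}\label{gap}
d(p,q)\geq\rho_-(p)+\frac\pi2-t+\rho_+(q).
\end{equation}
If $h_-(\Lambda)$ and $h_+(\Lambda^\perp)$ are both positive, then (\ref{gap}) and Lemma \ref{lines} (i) give
\[
h_-(\Lambda)+h_+(\Lambda^\perp)\leq t .
\]
If one of them vanishes, this bound is trivial. Inequality (\ref{gap}) also shows that $P_\mp^t\subset P_\pm^*=B_\pm$. By (\ref{key}) and (\ref{mass}) we conclude that $V\leq2Lt$.

If equality holds in either case, then $B_+$ and $P_-^t$ are nested compact sets of equal volume. The larger one is an axial body, hence the closure of its interior. Therefore $B_+=P_-^t=\{d(\cdot,B_-)\geq\pi/2+t\}$, and the last statement follows.
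\end{proof}

\section{The geodesic flow on a quarter-pinched two-sphere}\label{sec2}

\subsection{The chords of a disk}

Let $g$ be a positively curved metric on $S^2$ and $\gamma:\R/L\Z\to S^2$ a simple closed geodesic of unit speed. Let $D$ be one of the two disks which it bounds, and $\dot\gamma^\perp$ the unit normal pointing into $D$. Set
\[
A:=\R/L\Z\times[0,\pi],\qquad\omega:=\sin y\,dx\wedge dy=d(\cos y\,dx).
\]
For $(x,y)$ in the interior of $A$, the geodesic with initial velocity $\cos y\,\dot\gamma(x)+\sin y\,\dot\gamma^\perp(x)$ first returns to $\gamma$ after a finite time $l$. Its velocity is then
\[
\cos y'\,\dot\gamma(x')-\sin y'\,\dot\gamma^\perp(x'),\qquad y'\in(0,\pi).
\]
We call this arc a {\em chord} of $D$. For $y\in\{0,\pi\}$, the chord is by definition the arc of $\gamma$ which starts with velocity $\pm\dot\gamma(x)$ and ends at the first conjugate point, and $y'=y$. By \cite[Section 2.1]{abhs17}, the function $l$ is smooth on $A$, and $(x,y)\mapsto(x',y')$ is a diffeomorphism of $A$. The first variation formula and Santal\'o's formula read
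\begin{equation}\label{first}
dl=\cos y'\,dx'-\cos y\,dx,\qquad\int_Al\,\omega=2\pi\Area(D).
\end{equation}
In particular, $\sin y'\,dx'\wedge dy'=\omega$.

The pinching enters only through the next proposition, which is proved in the appendix.

\begin{prop}\label{pinch}
Assume that $g$ is $\frac14$-pinched and that its curvature is not constant. After multiplying $g$ by a suitable constant, the following hold for both disks bounded by $\gamma$:
\begin{enumerate}[(i)]
\item $\pi<L<2\pi$.
\item Every chord is injective and has length $l<\pi$.
\item If $u\not\equiv0$ solves the Jacobi equation $\ddot u+Ku=0$ along a chord, then the argument of $\dot u+iu$ increases along the chord by an amount in $(l,l+\pi)$.
\end{enumerate}
\end{prop}

We assume (i)--(iii) from now on. By (ii), given a real lift of $x$, we can lift $x'$ smoothly so that $0<x'-x<L$. Then
\begin{equation}\label{bdry}
x'-x=l\quad\mbox{for }y=0,\qquad x'-x=L-l\quad\mbox{for }y=\pi .
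\end{equation}

\subsection{The convex bodies of a disk}

Let $Q$ be the set of quadruples $\kappa=(x,y,x',y')$ such that $0<x'-x<L$ and either $y,y'\in(0,\pi)$ or $y=y'\in\{0,\pi\}$. Quadruples are taken modulo the simultaneous translation of $x$ and $x'$ by $L$. Those of the first kind are called {\em interior}. Put
\[
\alpha:=\frac{x'-x}2-\frac L4,\qquad\beta:=\frac{x'+x}2,\qquad m:=\frac{y'-y}2,\qquad n:=\frac{y'+y}2,
\]
and consider the unit speed great circle
\begin{equation}\label{Gamma}
\Gamma_\epsilon(\kappa):=\Bigl(e^{i\alpha}(\cos\epsilon\cos m+i\sin\epsilon\cos n),\ e^{i\beta}(\cos\epsilon\sin m-i\sin\epsilon\sin n)\Bigr)\in S^3 .
\end{equation}
If $\kappa$ is interior and $0<\epsilon<\pi$, the second component has an argument $\theta\in(\beta-\pi,\beta)$. With this choice of angle we regard $\Gamma_\epsilon(\kappa)$ as a point of $X$. For the other quadruples, $\Gamma_\epsilon(\kappa)$ lies on the axis. Since $\sin^2n-\sin^2m=\sin y\sin y'$, we have along (\ref{Gamma})
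\begin{equation}\label{radial}
\partial_\epsilon\sin^2r=\sin2\epsilon\,\sin y\,\sin y' .
\end{equation}

The vectors
\[
E_1:=(-e^{i\alpha}\sin m,\ e^{i\beta}\cos m),\qquad E_2:=(ie^{i\alpha}\sin n,\ ie^{i\beta}\cos n)
\]
complete $\Gamma_0$ and $\Gamma_{\pi/2}$ to an orthonormal basis of $\R^4$. Differentiation gives
\begin{gather*}
\langle d\Gamma_0,\Gamma_{\pi/2}\rangle=\tfrac12(\cos y'\,dx'-\cos y\,dx),\\
\langle d\Gamma_0,E_1\rangle=dm,\qquad\langle d\Gamma_0,E_2\rangle=\tfrac12(\sin y'\,dx'-\sin y\,dx),\\
\langle d\Gamma_{\pi/2},E_1\rangle=\tfrac12(\sin y'\,dx'+\sin y\,dx),\qquad\langle d\Gamma_{\pi/2},E_2\rangle=-dn .
\end{gather*}
As $\Gamma_\epsilon=\cos\epsilon\,\Gamma_0+\sin\epsilon\,\Gamma_{\pi/2}$, the differential of $\Gamma$ in all five variables is
\begin{equation}\label{dGamma}
d\Gamma=\Bigl(d\epsilon+\tfrac12(\cos y'\,dx'-\cos y\,dx)\Bigr)\partial_\epsilon\Gamma+(\re\eta_\epsilon)E_1+(\im\eta_\epsilon)E_2,
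\end{equation}
where
\begin{equation}\label{eta}
2\eta_\epsilon:=e^{-i\epsilon}(dy'+i\sin y'\,dx')-e^{i\epsilon}(dy+i\sin y\,dx).
\end{equation}

Now let $(x,y,x',y')$ be the quadruple of a chord of $D$, and define
\[
Z_s:A\to X,\qquad Z_s(x,y):=\Gamma_{(\pi-l)/2+s}(x,y,x',y'),\qquad0\leq s\leq\pi/2 .
\]
The parameter $\epsilon$ lies in $(0,\pi/2)$ for $Z_0$, and in $(\pi/2,\pi)$ for $Z_{\pi/2}$.

\begin{prop}\label{bodies}
The sets $Z_0(A)$ and $Z_{\pi/2}(A)$ are the boundaries of axial bodies $B\subset H_+$ and $P\subset H_-$ with the following properties:
\begin{enumerate}[(i)]
\item The poles of $B$ are at $\xi=\pm(\pi/2-L/4)$, and those of $P$ at $\xi=\pi\pm L/4$.
\item Away from the poles both boundaries are smooth, and $\partial_\epsilon\Gamma$ is the outer unit normal of $B$ and the inner unit normal of $P$.
\item Near each pole, the boundary satisfies $\xi-\xi_{\rm pole}=O(r^2)$.
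\item $B^*=P$ and $P^*=B$.
\end{enumerate}
\end{prop}

\begin{proof}
{\em Local convexity.} By (\ref{first}), the first term of (\ref{dGamma}) vanishes along $Z_s$, so $\partial_\epsilon\Gamma$ is normal to $Z_s$. We claim that $Z_s$ is an immersion on the interior of $A$ for each $s\in[0,\pi/2]$. A non-zero tangent vector there gives a variation of chords. The normal component $u$ of this variation is a non-trivial solution of the Jacobi equation, and
\[
u(0)=-\sin y\,dx,\quad\dot u(0)=dy,\qquad u(l)=\sin y'\,dx',\quad\dot u(l)=-dy' .
\]
If the vector is in the kernel of $dZ_s$, then (\ref{eta}) with $2\epsilon=\pi-l+2s$ gives
\[
(\dot u+iu)(l)=e^{i(l-2s)}(\dot u+iu)(0).
\]
No number in $[l-\pi,l]$ is congruent modulo $2\pi$ to a number in $(l,l+\pi)$. So this contradicts Proposition \ref{pinch} (iii), and the claim follows.

In a development, $Z_{\pi/2}$ is the unit normal of $Z_0$. Hence $dZ_s=dZ_0\circ(\cos s+\sin s\;S)$, where $S$ is the shape operator of $Z_0$. By the claim, the eigenvalues of $S$ are positive. The shape operator of $Z_{\pi/2}$ with respect to its normal $-\partial_\epsilon\Gamma=Z_0$ is $S^{-1}$, which is also positive.

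{\em The surfaces are graphs.} Let $s\in\{0,\pi/2\}$. The factor multiplying $e^{i\alpha}$ in (\ref{Gamma}) stays in the right half-plane if $s=0$, and in the left half-plane if $s=\pi/2$. So $\xi\circ Z_s$ lifts to a smooth real function on $A$. By (\ref{bdry}) it is constant on each boundary circle, with the values listed in (i).

By (\ref{radial}), in the interior of $A$ the $r$-component of $\partial_\epsilon\Gamma$ is positive for $s=0$ and negative for $s=\pi/2$. Therefore $(\xi,\theta)\circ Z_s$ is a local diffeomorphism there. In particular, $\xi\circ Z_s$ has no interior critical point, so it maps the interior of $A$ into the open interval $I$ between its boundary values. The map
\[
(\xi,\theta)\circ Z_s:{\rm int}(A)\to I\times\R/L\Z
\]
is then proper, hence a covering. It has one sheet, because $\theta-x$ is bounded on the universal cover. As $r\to0$ at $\partial A$, Lemma \ref{graph} provides the bodies $B$ and $P$, and (i) and (ii) hold.

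{\em The poles.} Near $y=0$ we have $y'=O(y)$ and $\xi=\alpha+\epsilon+O(y^2)$. By (\ref{first}),
\[
2\,d(\alpha+\epsilon)=(1-\cos y')\,dx'-(1-\cos y)\,dx=O(y^2).
\]
On the other hand, $\sin r\geq\sin\epsilon\,\sin n\geq cy$ for some $c>0$. This proves (iii) at one pole. The other pole is treated in the same way, using $\alpha-\epsilon$.

{\em Polarity.} For $(x,y)$ in the interior of $A$, let $v$ and $\nu$ be the points of $M$ which represent $Z_0(x,y)$ and $Z_{\pi/2}(x,y)$. In a development, the tangent plane of $\partial B$ at $v$ is $\{v'\mid\nu\cdot v'=1\}$, so $\nu$ is the gradient of the gauge of $B$ at $v$. The angles of $v$ and $\nu$ both lie in $(\beta-\pi,\beta)$, so the angle of $\nu$ is the one chosen in Lemma \ref{support}. Hence $\nu\in B^*$, and $\nu\cdot v=1$ holds in $M$.

By continuity and homogeneity, the product of a point of $P$ and a point of $B$ is at most $1$. Moreover, every boundary point of either body has product $1$ with some point of the other. This proves (iv).
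\end{proof}

\subsection{The volumes of the bodies and the Riemannian area}

\begin{prop}\label{volume}
The bodies of Proposition \ref{bodies} satisfy
\[
\vol P-\vol B=\frac\pi2\Area(D)+\frac{L^2}4-\frac{\pi L}2 .
\]
\end{prop}

\begin{proof}
The two-form $\Omega:=\frac12\sin^2r\,d\xi\wedge d\theta$ is smooth on $S^3\setminus\{z=0\}$ and vanishes on $\{w=0\}$. It is invariant under rotations of $z$ and of $w$, and $d\Omega$ is the volume form. For this orientation the frame $(\partial_\epsilon\Gamma,E_2,E_1)$ is positive, as one sees at $\epsilon=0$ and $m>0$, where $E_1=\partial_r$.

Restrict (\ref{Gamma}) to the quadruples of chords, and orient $A$ by $dx\wedge dy$. By (\ref{dGamma}), the volume form pulls back to $d\epsilon\wedge J_\epsilon$, where $J_\epsilon:=\im\eta_\epsilon\wedge\re\eta_\epsilon$. Expanding (\ref{eta}), we find
\begin{equation}\label{J}
J_\epsilon=\frac\omega2+\cos2\epsilon\;J'+\sin2\epsilon\;J'',\qquad J''=\frac14\bigl(\sin y\sin y'\,dx'\wedge dx+dy'\wedge dy\bigr),
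\end{equation}
for a two-form $J'$ on $A$ whose expression is not needed. For a smooth function $f:A\to(-\pi/2,\pi/2)$ set $G(f):=\int_A\Gamma_f^*\Omega$. The boundary of $A$ is mapped to the axis, so Stokes' theorem gives
\begin{equation}\label{G}
G(f)=G(0)+\int_A\int_0^fJ_\epsilon\,d\epsilon .
\end{equation}

Take $f=(\pi-l)/2$. In the interior of $A$, the form $J_{f+s}$ does not vanish for $s\in[0,\pi/2]$, because $Z_s$ is an immersion. It is positive, because $J_f+J_{f+\pi/2}=\omega$. By Proposition \ref{bodies} (ii), $Z_0$ therefore preserves the boundary orientation and $Z_{\pi/2}$ reverses it. Since $\Gamma_{f+\pi/2}=-\Gamma_{f-\pi/2}$, we get
\[
\vol B=G(f),\qquad\vol P=-G(f-\pi/2).
\]
By (\ref{J}) and (\ref{G}),
\begin{equation}\label{diff}
\vol B-\vol P=\int_A\Bigl(f-\frac\pi4\Bigr)\omega+\int_A\bigl(2\,\Gamma_0^*\Omega+J''\bigr).
\end{equation}
The first integral equals $\pi L/2-\pi\Area(D)$, by (\ref{first}). For the second one we use $2\,\Gamma_0^*\Omega=\frac12\sin^2m\,dx'\wedge dx$ and (\ref{first}):
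\begin{align*}
4\bigl(2\,\Gamma_0^*\Omega+J''\bigr)&=(1-\cos y\cos y')\,dx'\wedge dx+dy'\wedge dy\\
&=l\,\omega+d\bigl((x'-x-l\cos y)\,dx+y'\,dy\bigr).
\end{align*}
By (\ref{bdry}), the one-form in brackets restricts to $0$ on $\{y=0\}$ and to $L\,dx$ on $\{y=\pi\}$. So the second integral in (\ref{diff}) equals $\frac14(2\pi\Area(D)-L^2)$, and the formula follows.
\end{proof}

\subsection{Common perpendiculars and closed geodesics}

Let $D_+$ and $D_-$ be the two disks bounded by $\gamma$. Let $\iota$ be the isometry of $X$ which maps $z$ to $-\bar z$ and $\theta$ to $\theta-L/2$. It exchanges $H_+$ and $H_-$. We denote by $B_+,P_+$ the bodies of $D_+$, and by $B_-,P_-$ the images under $\iota$ of the bodies of $D_-$. By Proposition \ref{bodies} (i), both arcs of the axis between $B_+$ and $B_-$ have length $L/2$, and both arcs between $P_+$ and $P_-$ have length $\pi-L/2$.

For $\kappa=(x,y,x',y')\in Q$ set $\hat\kappa:=(x',y',x+L,y)$. This substitution changes $(\alpha,\beta,m,n)$ into $(-\alpha,\beta+L/2,-m,n)$, so
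\[
\iota\,\Gamma_\epsilon(\hat\kappa)=\Gamma_{\pi-\epsilon}(\kappa).
\]
Let $Q_+$ be the set of quadruples of chords of $D_+$, and $Q_-$ the set of those $\kappa$ for which $\hat\kappa$ is the quadruple of a chord of $D_-$. Denote the lengths of these chords by $l_+$ and $l_-$. The four boundaries consist of the points $\Gamma_\epsilon(\kappa)$ with the following parameters:
\begin{equation}\label{table}
\begin{array}{c|cc|cc}
&\partial B_+&\partial P_-&\partial B_-&\partial P_+\\ \hline
\kappa\in&Q_+&Q_-&Q_-&Q_+\\
\epsilon=&(\pi-l_+)/2&l_-/2&(\pi+l_-)/2&\pi-l_+/2
\end{array}
\end{equation}
For the first two bodies $\epsilon<\pi/2$ and $\partial_\epsilon\Gamma$ points outwards. For the last two $\epsilon>\pi/2$ and $\partial_\epsilon\Gamma$ points inwards.

An interior quadruple in $Q_+\cap Q_-$ describes two chords which fit together to a closed geodesic of length $l_++l_-$. This geodesic is simple, by Proposition \ref{pinch} (ii).

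\begin{lem}\label{perp}
Let $(C,C')$ be either $(B_+,B_-)$ or $(P_-,P_+)$, and let $p\in C$ and $q\in C'$ realise $d(C,C')$. Then either $p$ and $q$ are both poles, or they correspond in (\ref{table}) to the same interior quadruple. Consequently, there are simple closed geodesics of lengths $T_1$ and $T_2$ such that
\[
d(B_+,B_-)=\frac{T_1}2,\qquad d(P_+,P_-)=\pi-\frac{T_2}2 .
\]
\end{lem}

\begin{proof}
The bodies lie in opposite open hemispheres, so $p$ and $q$ are distinct boundary points. Suppose that $p$ is a pole and $q$ is not. Move $p$ along $\partial C$, keeping its angle equal to that of $q$. By (\ref{dist}) and Proposition \ref{bodies} (iii), $\cos d(\cdot,q)$ changes by $r\sin r(q)+O(r^2)$. This is positive for small $r>0$, contradicting minimality. The same argument applies with $p$ and $q$ exchanged.

Now let $p=\Gamma_{\epsilon_0}(\kappa)$ and $q=\Gamma_{\epsilon_1}(\kappa')$, with $\kappa$ and $\kappa'$ interior. A shortest path from $p$ to $q$ misses the axis and is normal to both boundaries. So it follows the geodesic $\Gamma_\epsilon(\kappa)$ from $\epsilon_0$ to $\epsilon_0+d(p,q)<3\pi/2$, and it arrives with velocity $\partial_\epsilon\Gamma_{\epsilon_1}(\kappa')$. By (\ref{radial}), $r$ is decreasing at $q$, and hence $\epsilon_0+d(p,q)\in(\pi/2,\pi)$.

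The geodesics $\Gamma_\epsilon(\kappa)$ and $\Gamma_\epsilon(\kappa')$ in $X$ thus agree up to a shift of the parameter. Going backwards from $q$, each reaches the first maximum of $r$ at $\epsilon=\pi/2$, so the shift is zero. The point $\Gamma_{\pi/2}$ has angle $\beta-\pi/2$, which determines $\beta$ modulo $L$. The velocity $-\Gamma_0$ at this point then determines $m$ and $\alpha$, as $|m|<\pi/2$ and $|\alpha|<L/4$. Finally, the first component of $\Gamma_{\pi/2}$ determines $n$. Therefore $\kappa=\kappa'$.

In this case the formulas for the distances follow from (\ref{table}), with $T_j=l_++l_-$. If $p$ and $q$ are poles, they hold with $T_j=L$.
\end{proof}

\subsection{Proof of the main theorem}

The theorem is clear for metrics of constant curvature, so we exclude them. Let $\gamma$ be a shortest closed geodesic. It is simple, by the theorem of Calabi and Cao \cite{cc92} that shortest closed geodesics on non-negatively curved two-spheres are simple. Scale $g$ as in Proposition \ref{pinch}, so that $L=\ell_{\min}(g)\in(\pi,2\pi)$. The bodies $B_\pm$ and $P_\pm$ satisfy the standing assumptions of Theorem \ref{convex}, and by Proposition \ref{volume}
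\begin{equation}\label{V}
2V=\pi\Area(S^2,g)+L^2-2\pi L .
\end{equation}

By Lemma \ref{perp} and the minimality of $L$, we have $d(B_+,B_-)\geq L/2$. Both arcs of the axis between these bodies have length $L/2$. So $d(B_+,B_-)=L/2$, and Theorem \ref{convex} (i) applies with $t=(L-\pi)/2>0$. It gives $V\geq L(L-\pi)$, which by (\ref{V}) means
\[
\pi\Area(S^2,g)\geq L^2 .
\]

Next, Theorem \ref{convex} (ii) applies with $t=(T_2-\pi)/2$, which is positive because $T_2\geq L$. It gives $V\leq L(T_2-\pi)$. By (\ref{V}),
\[
\pi\Area(S^2,g)\leq2LT_2-L^2\leq2L\,\ell_{\max}(g)-L^2=\ell_{\max}(g)^2-\bigl(\ell_{\max}(g)-L\bigr)^2 .
\]

Assume that one of the two inequalities of the theorem is an equality. Then equality holds in the corresponding part of Theorem \ref{convex}, so every point of $\partial B_+$ realises the distance $L/2$ to $B_-$. By Lemma \ref{perp}, every chord of $D_+$ which is transverse to $\gamma$ is part of a simple closed geodesic of length $L$. Every geodesic other than $\gamma$ contains such a chord, by Lemma \ref{chord} below. Hence $g$ is Zoll.

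Conversely, if $g$ is Zoll then $\ell_{\min}(g)=\ell_{\max}(g)$. The two bounds for the area then coincide, and both are attained. \qed

\begin{rem}\label{final}
The constant $1/4$ is needed for the convexity of the bodies, through the upper bound in Proposition \ref{pinch} (iii), and for the inequality $L>\pi$. Our argument does not determine the smallest pinching constant for which $\rho_{\rm sys}\leq\pi$. Nor does it decide whether $\pi\Area(S^2,g)\leq\ell_{\max}(g)^2$ holds for every positively curved metric.
\end{rem}

\appendix

\section{Comparison estimates for chords}

We use three known facts about a smooth metric on $S^2$ with $1\leq K\leq4$.
\begin{enumerate}[(a)]
\item The injectivity radius is at least $\pi/2$, so every geodesic loop has length at least $\pi$ (Klingenberg, see \cite[Theorem 2.6.9]{kli82}).
\item If some simple closed geodesic has length $\pi$, then $K\equiv4$ (Calabi, see \cite{ah98,how}).
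\item Every simple closed geodesic has length at most $2\pi$. The same bound holds for the total length of two simple geodesic loops which meet only at their common base point and bound a convex two-gon. These are consequences of Toponogov's theorem, see \cite[Appendix A.3]{abhs17}.
\end{enumerate}

The next lemma comes from the well known concavity properties of the distance to a convex boundary, compare \cite{ab03}. We give a proof because we need the strict inequality.

\begin{lem}\label{chord}
Assume that $K\geq1$, and let $D$ be a disk bounded by a simple closed geodesic $\gamma$. Let $c:[0,l]\to D$ be a unit speed geodesic which maps $(0,l)$ into the interior of $D$. Then $l\leq\pi$. If $K>1$ along $c$, then $l<\pi$.
\end{lem}

\begin{proof}
Let $f(t):=d(c(t),\gamma)$. Comparison of focal distances gives $f(t)\leq\pi/2$, with strict inequality if $K(c(t))>1$. Choose $k\in(0,1)$, or $k=1$ if $K>1$ along $c$. Then $kf<\pi/2$.

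Fix $t_0\in(0,l)$ and put $a:=f(t_0)$. Let $\sigma:[0,a]\to D$ be a shortest segment from $\gamma$ to $c(t_0)$, with parallel unit normal $E$, and write $\dot c(t_0)=\cos\vartheta\,\dot\sigma+\sin\vartheta\,E$. Consider a variation of $\sigma$ by curves from $\gamma$ to $c(t)$ with variation field
\[
\frac sa\cos\vartheta\;\dot\sigma(s)+\frac{\cos ks}{\cos ka}\sin\vartheta\;E(s).
\]
The lengths $\hat f(t)$ of these curves satisfy $\hat f\geq f$, $\hat f(t_0)=a$ and $\hat f'(t_0)=\cos\vartheta$. As $\gamma$ and $c$ are geodesics, the second variation has no boundary terms, and
\begin{equation}\label{second}
\hat f''(t_0)=\frac{\sin^2\vartheta}{\cos^2ka}\int_0^a\bigl(k^2\sin^2ks-K\cos^2ks\bigr)\,ds\leq-k\sin^2\vartheta\,\tan ka .
\end{equation}
So $F:=\sin kf$ is touched from above at $t_0$ by the smooth function $\hat F:=\sin k\hat f$, and $\hat F''+k^2\hat F\leq0$ at $t_0$.

Suppose that $l\geq\pi/k$. By the above, the quotient $F(t)/\sin kt$ on $(0,\pi/k)$ is a concave function of the variable $-\cot kt$, which ranges over $\R$. Being positive, it is constant. Hence $F(\pi/k)=0$, and $l=\pi/k$. Thus $l\leq\pi/k$ in any case, and letting $k\to1$ we get $l\leq\pi$.

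If $K>1$ along $c$ and $l=\pi$, we take $k=1$ and find that $F$ is a multiple of $\sin t$. At $t_0=\pi/2$ we then have $\cos\vartheta=0$, and the inequality in (\ref{second}) is strict. So $\hat F''(t_0)<-F(t_0)=F''(t_0)$, which is impossible because $\hat F$ touches $F$ from above.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pinch}]
First scale $g$ so that $1\leq K\leq4$. By (a), (b) and (c) we have $\pi<L\leq2\pi$. Every chord has length $l\leq\pi$, and $l<\pi$ if $K>1$ along it. For transverse chords this is Lemma \ref{chord}, and for the chords contained in $\gamma$ it is Sturm's comparison theorem.

The chords contained in $\gamma$ are injective, since $l<L$. By (a), a transverse chord which is not injective is a simple loop of length $\pi$ based on $\gamma$. Then (c) gives $L+\pi\leq2\pi$, a contradiction.

The argument $\phi$ of $\dot u+iu$ solves
\begin{equation}\label{pruefer}
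\dot\phi=\cos^2\phi+K\sin^2\phi .
\end{equation}
Let $\psi$ be the solution of $\dot\psi=\cos^2\psi+4\sin^2\psi$ with the same initial value. Then $\psi(\pi)=\psi(0)+2\pi$, and $\dot\psi>1$ except at isolated times. Therefore
\[
\phi(l)-\phi(0)\leq\psi(l)-\psi(0)\leq2\pi-(\pi-l)=l+\pi .
\]
If $l<\pi$, the second inequality is strict. If $l=\pi$, then $K$ is not identically $4$ along the chord, and the first inequality is strict. In all cases
\begin{equation}\label{lead}
\phi(l)-\phi(0)<l+\pi .
\end{equation}

Finally, multiply $g$ by a constant slightly smaller than $1$. Then $K>1$, all chords have length less than $\pi$, and $\pi<L<2\pi$. The chords and the initial values $\phi(0)\in\R/2\pi\Z$ form a compact set, so (\ref{lead}) persists. Since $K>1$, equation (\ref{pruefer}) gives $\dot\phi>1$ except at isolated times, and hence $\phi(l)-\phi(0)>l$.
\end{proof}

\end{document}
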